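\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\trace}{\operatorname{trace}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\rn}{\mathbb R}
\newcommand{\cn}{\mathbb C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\Orb}{\mathcal O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\SU}[1]{\mathbf{SU}(#1)}

\begin{document}

\title[Harmonic morphisms from compact semisimple Lie groups]
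{Meromorphic and global harmonic morphisms\\ from the compact semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gudmundsson and Sakovich showed that the quotient of two members of an eigenfamily is a harmonic morphism. We prove the converse on every compact semisimple Lie group with a bi-invariant metric: each complex-valued harmonic morphism which, near every point of the group, is a quotient of real analytic functions arises in this way. We then determine all globally defined harmonic morphisms from these groups to surfaces. They are built from Hopf maps and rational functions. In particular, every harmonic morphism to a surface from a round sphere $S^m$, or from any other irreducible symmetric space of compact type, of dimension $m\ge 4$ is constant.
\end{abstract}

\maketitle

\section{Introduction}

The regular fibres of a harmonic morphism from a Riemannian manifold to a surface are minimal submanifolds of codimension two \cite{Bai-Eel}. The equations defining such maps are non-linear and over-determined, and there are few manifolds of dimension greater than four on which all global solutions are known. The standard reference for the subject is \cite{Bai-Woo-book}.

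In \cite{Gud-Sak}, Gudmundsson and Sakovich introduced \emph{eigenfamilies} and used them to construct harmonic morphisms on open and dense subsets of
$$\mathbf{SO}(n),\ \ \SU n\ \ \text{and}\ \ \mathbf{Sp}(n).$$
Nordstr\"om \cite{Nor} treated $G_2$. Riedler \cite{Rie-thesis} obtained eigenfunctions from the highest weight vectors of arbitrary irreducible representations, and Gudmundsson and Munn \cite{Gud-Mun} have recently used these to prove local existence on every isotropy irreducible homogeneous space. Eigenfamilies on spheres and on closed manifolds are studied in \cite{Rie,Rie-Sif}.

Local existence on the compact semisimple groups is thus settled. We address two questions that it leaves open. Which harmonic morphisms come from eigenfamilies? When is there a solution defined on the whole group?

Theorem \ref{theo:converse} answers the first question. A quotient of members of an eigenfamily is meromorphic, in the real analytic sense, and we show that this necessary condition is also sufficient. No algebraicity is assumed; it is part of the conclusion. By Theorem \ref{theo:weight}, the numerator and the denominator are matrix coefficients of a single irreducible representation. We do not list all eigenfamilies. By \cite{Rie}, that would include the classification of the homogeneous polynomial harmonic morphisms $\rn^m\to\cn$.

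Theorem \ref{theo:global} answers the second question by giving all global solutions explicitly. Among the simple groups only those of rank one carry any. The closest earlier results are the classification for $S^3=\SU 2$ by Baird and Wood \cite{Bai-Woo}, which we use, and the non-existence theorem for $S^4$ and $\cn P^2$ due to Wood \cite{Woo} and Ville \cite{Vil}, which rests on four-dimensional twistor theory. Eells and Yiu \cite{Eel-Yiu} dealt with maps between spheres whose components are harmonic homogeneous polynomials of the same degree. Corollary \ref{coro:symmetric} gives non-existence, without any assumption on the map, for all irreducible symmetric spaces of compact type of dimension at least four. As far as we know, this is new even for the spheres $S^m$ with $m\ge5$.

Manifolds and Lie groups are assumed to be connected unless they occur as subsets or subgroups. For the Lie theory that we use see \cite{Kna}.

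\section{Harmonic Morphisms}

A map between Riemannian manifolds is a \emph{harmonic morphism} if it pulls back local harmonic functions to harmonic functions. For complex-valued functions on $(M,g)$ let $\tau$ be the Laplace--Beltrami operator and put
$$\kappa(\phi,\psi)=g(\operatorname{grad}\phi,\operatorname{grad}\psi),$$
where $g$ is extended complex bilinearly. By \cite{Fug,Ish}, a function $\phi$ is a harmonic morphism if and only if
$$\tau(\phi)=0\ \ \text{and}\ \ \kappa(\phi,\phi)=0.$$
The same equations, read in holomorphic charts, describe the harmonic morphisms to the Riemann sphere $\cn P^1$.

\begin{definition}\cite{Gud-Sak}
A set $\mathcal E$ of smooth functions $M\to\cn$ is an \emph{eigenfamily} on $M$, with eigenvalues $\lambda,\mu\in\cn$, if all $P,Q\in\mathcal E$ satisfy $\tau(P)=\lambda P$ and $\kappa(P,Q)=\mu PQ$.
\end{definition}

The homogeneous polynomials of a given degree in the members of an eigenfamily again form an eigenfamily \cite{Gud-Sak}. The construction of that paper can therefore be stated as follows.

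\begin{theorem}\cite{Gud-Sak}\label{theo:GS}
If $P,Q$ are linearly independent members of an eigenfamily, then $P/Q$ is a non-constant harmonic morphism on $\{Q\ne0\}$.
\end{theorem}

\begin{definition}
Let $M$ be real analytic. A real analytic complex-valued function $\phi$ on an open and dense subset of $M$ is \emph{meromorphic on $M$} if every point of $M$ has a connected neighbourhood carrying real analytic complex-valued functions $p$ and $q\not\equiv0$ such that $q\phi=p$ wherever both sides are defined.
\end{definition}

In the next three theorems, which are our main results, $K$ is a compact semisimple Lie group with any bi-invariant Riemannian metric.

\begin{theorem}\label{theo:converse}
A non-constant meromorphic function $\phi$ on $K$ is a harmonic morphism if and only if $\phi=P/Q$ for an eigenfamily $\{P,Q\}$ on $K$.
\end{theorem}

By a \emph{matrix coefficient} of a representation $\pi$ we mean a function $x\mapsto\trace(A\pi(x))$, where $A$ is any endomorphism. We write $\delta$ for half the sum of the positive roots.

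\begin{theorem}\label{theo:weight}
An eigenfamily on $K$ with a non-zero member consists of matrix coefficients of a single irreducible representation. If $\omega$ is its highest weight then
$$\lambda=-\ip{\omega}{\omega+2\delta}\ \ \text{and}\ \ \mu=-|\omega|^2.$$
\end{theorem}

Every irreducible representation occurs here, see \cite{Rie-thesis} or \cite[Lemma 6.1]{Gud-Mun}. In the next statement, the elements of $\SU2$ act on $\cn P^1$ as M\"obius transformations.

\begin{theorem}\label{theo:global}
Let $K=K_1\times\dots\times K_m$ be simply connected, with simple factors $K_i$. The non-constant harmonic morphisms $K\to\cn P^1$ are exactly the maps
\begin{equation}\label{eq:tower}
(x_1,\dots,x_m)\mapsto\big(R_k\circ x_{i_k}^{\pm1}\circ\dots\circ R_1\circ x_{i_1}^{\pm1}\big)(p).
\end{equation}
Here $k\ge1$, the indices $i_1,\dots,i_k$ are distinct with $K_{i_j}=\SU2$, the signs are arbitrary, $p\in\cn P^1$, and the $R_j$ are non-constant rational functions.
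\end{theorem}

\begin{corollary}\label{coro:symmetric}
Let $M=K/H$ be a normal homogeneous space, where $K$ is compact semisimple and its Lie algebra has no ideal $\mathfrak{su}(2)$. Then every harmonic morphism from $M$ to a surface is constant. This applies to the compact simple Lie groups of rank at least two and to the irreducible symmetric spaces of compact type of dimension at least four.
\end{corollary}

\begin{proof}
We may take $K$ simply connected. The projection $K\to M$ is a Riemannian submersion with totally geodesic fibres, hence a harmonic morphism. A non-constant harmonic morphism $M\to N^2$ thus gives one from $K$ to the universal cover of $N$. This map is open \cite{Fug}, so the cover is compact and conformal to $\cn P^1$. That contradicts Theorem \ref{theo:global}. For an irreducible symmetric space of compact type, an ideal $\mathfrak{su}(2)$ occurs in the isometry algebra only if the space is covered by $S^2$ or $S^3$.
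\end{proof}

\begin{example}
Neither meromorphy nor semisimplicity can be dropped from Theorem \ref{theo:converse}. If $z/w$ is the Hopf map on $\SU2$, then $\exp(z/w)$ is a harmonic morphism on an open and dense set which is not meromorphic. The Weierstrass $\wp$-function is a meromorphic harmonic morphism on a flat torus, where any two members of an eigenfamily are linearly dependent \cite{Rie-Sif}.
\end{example}

\section{The complexified Lie group}

From now on $K$ is simply connected, unless otherwise stated, and $n=\dim K\ge3$. Let $G$ be its complexification, and $\fk\subset\fg$ the Lie algebras. The ring $\cn[G]$ of regular functions consists of the finite sums of matrix coefficients. It is a unique factorisation domain whose units are constant.

Let $\ip{\cdot}{\cdot}$ be the complex bilinear extension of $-g$ to $\fg$. It is positive definite on $i\fk$. We fix a maximal torus $T\subset K$ and positive roots, and use this form to regard weights as elements of $\fa=i\Lie(T)$. Define
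$$\rho(\exp(H)k)=|H|\quad(H\in i\fk,\ k\in K),\qquad\Omega_r=\{z\in G\,|\ \rho(z)<r\}.$$
Thus $\rho$ is the distance from the origin in the symmetric space $G/K$. The tubes $\Omega_r$ are $K\times K$-invariant and deformation retract onto $K$.

Let $X_1,\dots,X_n$ be an orthonormal basis of $\fk$, viewed as real left-invariant vector fields on $G$. Let $Y_a$ be the real field generated by $iX_a\in\fg$ and $Z_a=\frac12(X_a-iY_a)$. The $Z_a$ commute with the $\bar Z_b$. Since $X_a(\rho)=0$ and $\rho$ is a distance function, we have
\begin{equation}\label{eq:rho}
\sum_aZ_a(\rho^2)^2=-\rho^2.
\end{equation}

For a holomorphic function $f$ and $X\in\fg$, let $X(f)(x)=\frac d{dt}f(x\exp tX)|_{t=0}$. Define the $\fg$-valued function $Df$ by $\ip{Df}X=X(f)$. The operators $\tau$ and $\kappa$ extend to bi-invariant operators on holomorphic functions:
$$\tau(f)=\sum_aZ_a^2(f),\qquad\kappa(f,h)=\sum_aZ_a(f)Z_a(h)=-\ip{Df}{Dh}.$$
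Holomorphic identities valid on $K$ persist on every tube where they make sense. For $X,Y\in\fg$ we have
\begin{equation}\label{eq:MC}
\ip{X(Df)}Y-\ip{Y(Df)}X=\ip{Df}{[X,Y]}.
\end{equation}

\begin{lemma}\label{lemm:flow}
Let $f$ be holomorphic on an open subset of $G$ with $\kappa(f,f)=\mu$ constant. Then the local flow of the vector field $x\mapsto x\cdot Df(x)$ is $x\mapsto x\exp(tDf(x))$. Along it $Df$ is constant and $f$ has derivative $-\mu$.
\end{lemma}

\begin{proof}
With $X=Df(x)$, equation \eqref{eq:MC} gives $\ip{X(Df)}Y=\frac12Y\ip{Df}{Df}=0$ at $x$, for all $Y$. So $Df$ is constant along the integral curves, and the rest follows.
\end{proof}

\begin{lemma}\label{lemm:closure}
Let $X=X_s+X_n$ be the Jordan decomposition of $X\in\fg$ and let $A$ be the Zariski closure of $\exp(\cn X)$.
\begin{enumerate}
\item[i.] If $X$ is orthogonal to $\Lie(A)$, then $X$ is nilpotent.
\item[ii.] If $\ip X\cdot$ restricts to the differential of an algebraic character of $A$, then $X_s$ is conjugate to an element of a fixed countable subset of $\fa$.
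\end{enumerate}
\end{lemma}

\begin{proof}
The commutative group $A$ is the product of an algebraic torus $A_s$ and a unipotent group, with $X_s\in\Lie(A_s)$. On each simple ideal our form is a multiple of the Killing form, so $X_n$ is orthogonal to everything commuting with it. Hence $\ip X\cdot=\ip{X_s}\cdot$ on $\Lie(A_s)$. After a conjugation, $A_s$ is one of the countably many subtori of $T^\cn$. Then $\Lie(A_s)$ is the complex span of a subspace of $\fa$, on which the form is positive definite and the differentials of characters are real. Both statements follow.
\end{proof}

We call a dominant weight $\nu$ a \emph{constituent} of a function $F$ on $K$ if the Peter--Weyl component of $F$ belonging to the irreducible representation $\pi_\nu$ is non-zero.

\begin{lemma}\label{lemm:growth}
Let $F$ be holomorphic on $G$ with constituent $\nu$, and let $H\in\fa$. Then there is a constant $C$ such that for all $t\ge0$
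$$m_H(t):=\max_{k,l\in K}\log|F(k\exp(tH)l)|\ \ge\ t\ip\nu H-C.$$
\end{lemma}

\begin{proof}
For $\pi=\pi_\nu$ the component in question is
$$\dim\pi\int_KF(zk)\,\overline{\trace\pi(k)}\,dk=\trace(A\pi(z)),\qquad A\ne0.$$
By irreducibility, $B\mapsto\max_{k,l}|\trace(A\pi(k)B\pi(l))|$ is a norm on the endomorphisms. Apply it to $B=\pi(\exp tH)$, which has the eigenvalue $e^{t\ip\nu H}$.
\end{proof}

\section{Meromorphic harmonic morphisms}

In this section we prove Theorem \ref{theo:converse}. The passage from analysis to algebra is provided by the following result on the equation $\tau(\log F)=c$, whose proof is given in Appendix \ref{app}.

\begin{theorem}\label{theo:regular}
Let $c\in\cn$ and let $F:K\to\cn$ be a real analytic solution of
\begin{equation}\label{eq:log}
F\,\tau(F)-\kappa(F,F)=cF^2.
\end{equation}
Then $F$ is the restriction of an element of $\cn[G]$.
\end{theorem}

\begin{proposition}\label{prop:converse}
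Let $\phi$ be a non-constant meromorphic harmonic morphism on $K$. Then $\phi=P/Q$ with coprime $P,Q\in\cn[G]$, and $\{P,Q\}$ is an eigenfamily.
\end{proposition}

\begin{proof}
\emph{Step 1: $\phi$ is rational.} The function $\phi$ extends meromorphically to a small tube $\Omega_r$. This tube is Stein, because $\rho^2$ is strictly plurisubharmonic near $K$, and $H^2(\Omega_r,\mathbb Z)=H^2(K,\mathbb Z)=0$. By the solution of the second Cousin problem, $\phi=p/q$ with $p,q$ holomorphic on $\Omega_r$ and $\{p=q=0\}$ of codimension at least two. Since
$$\tau(\log\phi)=\frac{\tau(\phi)}\phi-\frac{\kappa(\phi,\phi)}{\phi^2}=0,$$
the meromorphic functions $\tau(\log p)$ and $\tau(\log q)$ coincide. Their common value $f$ is holomorphic off $\{p=q=0\}$, hence everywhere. Let $c$ be the mean of $f$ over $K$ and solve $\tau(v)=f-c$ on $K$. By elliptic regularity $v$ is real analytic. Now $pe^{-v}$ and $qe^{-v}$ satisfy \eqref{eq:log}, so they are regular. Cancelling common factors gives $\phi=P/Q$ with $P,Q\in\cn[G]$ coprime. In particular $\{P=Q=0\}$ has codimension at least two in $G$.

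\emph{Step 2: $\kappa(\phi,Q)=0$.} For $x\in W=\{Q\ne0\}\subset G$ and $t\in\cn$ put
$$\Phi_t(x)=x\exp(tD\phi(x)).$$
By Lemma \ref{lemm:flow}, for small $t$ this is the local flow of a vector field, and it preserves $\phi$. The divergence of the field with respect to a bi-invariant holomorphic volume form $\mathrm{vol}$ is $-\tau(\phi)=0$. By analytic continuation, the identities
$$\Phi_t^*\mathrm{vol}=\mathrm{vol},\qquad P\circ\Phi_t=\phi\cdot(Q\circ\Phi_t)$$
hold on $W$ for all $t\in\cn$. The first says that $\Phi_t$ is a local biholomorphism. The second then says that $Q$ divides $P$ near $\Phi_t(x)$. As $\{P=Q=0\}$ contains no hypersurface germ, we get $Q(\Phi_t(x))\ne0$ for all $x\in W$ and $t\in\cn$.

Fix $x\in W$, put $X=D\phi(x)$ and let $A$ be as in Lemma \ref{lemm:closure}. The regular function $F=P-\phi(x)Q$ vanishes on $x\exp(\cn X)$, hence on $xA$. So $DF(x)=Q(x)X$ is orthogonal to $\Lie(A)$, and $X$ is nilpotent. Thus $t\mapsto Q(\Phi_t(x))$ is a polynomial without zeros. It is constant, and its derivative at $0$ is $-\kappa(\phi,Q)(x)$.

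\emph{Step 3: the eigenvalues.} From $P=\phi Q$ and Step 2 we obtain
$$\lambda:=\frac{\tau(P)}P=\frac{\tau(Q)}Q,\qquad
\mu:=\frac{\kappa(P,P)}{P^2}=\frac{\kappa(P,Q)}{PQ}=\frac{\kappa(Q,Q)}{Q^2}.$$
By coprimality $\lambda,\mu\in\cn[G]$. Given an algebraic homomorphism $\gamma:\cn^*\to G$ and $f\in\cn[G]$, let $\deg f$ be the highest exponent of $s$ in $f(a\gamma(s)b)$, regarded as a Laurent polynomial with coefficients in the integral domain $\cn[G\times G]$. This degree is additive on products and $\deg X(f)\le\deg f$ for $X\in\fg$. Hence $\deg\lambda\le0$ and $\deg\mu\le0$. The same holds for $\gamma^{-1}$, so $\lambda$ and $\mu$ are invariant under translation by $\gamma(\cn^*)$. These subgroups generate $G$, so $\lambda$ and $\mu$ are constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:converse}]
One implication is Theorem \ref{theo:GS}. For the other, write the given group as $K/\Gamma$, with $K$ simply connected and $\Gamma$ central of order $k$, and apply Proposition \ref{prop:converse} to the lift of $\phi$. The pair $(P,Q)$ is unique up to a constant factor, so $\Gamma$ acts on it by a character. The eigenfamily $\{PQ^{k-1},Q^k\}$ therefore descends to $K/\Gamma$.
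\end{proof}

A rational function on $G$ is a harmonic morphism on $K$ exactly when it is one on a non-compact real form with the dual semi-Riemannian metric. So the duality principle of \cite{Gud-Sak} produces all rational harmonic morphisms on those groups as well.

\section{The structure of eigenfamilies}

The members of an eigenfamily on $K$ lie in an eigenspace of $\tau$, so they belong to $\cn[G]$. For $F\in\cn[G]$ we write
$$V_F=DF/F:\{x\in G\,|\ F(x)\ne0\}\to\fg.$$
The next result implies Theorem \ref{theo:weight}, after lifting to the universal cover.

\begin{proposition}\label{prop:structure}
Let $\mathcal E\ne\{0\}$ be a linear space which is an eigenfamily on $K$. There is a dominant integral weight $\omega$ such that the following hold for each non-zero $F\in\mathcal E$.
\begin{enumerate}
\item[i.] $F$ is a matrix coefficient of $\pi_\omega$, and $\lambda=-\ip\omega{\omega+2\delta}$, $\mu=-|\omega|^2$.
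\item[ii.] $V_F$ takes its values in the adjoint orbit $\Orb=\Ad(G)\omega$.
\item[iii.] Let $F(x)\ne0$, let $L_x\subset G$ be the centraliser of $V_F(x)$, and let $\chi_x$ be its character with differential $\ip{V_F(x)}\cdot$. Then for all $l\in L_x$ and $F'\in\mathcal E$
$$F'(xl)=\chi_x(l)F'(x)\ \ \text{and}\ \ V_F(xl)=V_F(x).$$
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $F$ and write $V=V_F$. Lemma \ref{lemm:flow}, applied to $\log F$, and analytic continuation give
\begin{equation}\label{eq:scale}
F(x\exp tV(x))=e^{-\mu t}F(x),\qquad DF(x\exp tV(x))=e^{-\mu t}DF(x)
\end{equation}
for all $t\in\cn$. So $a\mapsto F(xa)/F(x)$ is multiplicative on $\exp(\cn V(x))$, and hence is a character of the Zariski closure. Its differential is $\ip{V(x)}\cdot$. By Lemma \ref{lemm:closure}, each invariant polynomial on $\fg$ takes only countably many values on the image of $V$. Since $\{F\ne0\}$ is connected, it takes only one. The semisimple part of $V(x)$ is therefore conjugate to a dominant $\omega\in\fa$ independent of $x$, and $\mu=-\ip VV=-|\omega|^2$.

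(i) Let $H\in\fa$ be dominant and suppose that the maximum $m_H(t)$ of Lemma \ref{lemm:growth} is attained at $x=k\exp(tH)l$. Then $\re\ip{V(x)}X=0$ for $X\in\fk$. So $V(x)\in i\fk$, and hence $V(x)\in\Ad(K)\omega$. It follows that
$$\frac d{ds}\Big|_{s=t}\log|F(k\exp(sH)l)|=\ip{\Ad(l)V(x)}H\le\ip\omega H.$$
This bounds the upper left derivative of the continuous function $m_H$, so $m_H(t)\le m_H(0)+t\ip\omega H$. By Lemma \ref{lemm:growth}, every constituent $\nu$ of $F$ satisfies
\begin{equation}\label{eq:dominance}
\ip{\omega-\nu}H\ge0\quad\text{for all dominant }H\in\fa.
\end{equation}
By \eqref{eq:scale}, $|\omega|^2$ is an eigenvalue of $\pi_\nu(\omega)$ for some constituent $\nu$, so $|\omega|^2\le\ip\nu\omega$. Also $|\nu|^2\le\ip\nu\omega$ by \eqref{eq:dominance}. Adding these gives $\nu=\omega$. Thus $\omega$ is a constituent, and $\lambda$ is as claimed. Any constituent $\nu$ has the same Casimir eigenvalue, so
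$$0=\ip{\omega-\nu}{\omega+\nu+2\delta}=|\omega-\nu|^2+2\ip{\omega-\nu}{\nu+\delta}\ge|\omega-\nu|^2.$$
Hence $\omega$ is the only constituent of $F$. Since $\mathcal E$ is closed under sums, $\omega$ does not depend on $F$.

(ii) Write $F=\trace(A\pi(\cdot))$ with $\pi=\pi_\omega$, and let $V(x)=V_s+V_n$ be the Jordan decomposition. The largest eigenvalue $|\omega|^2$ of $\pi(V_s)$ is simple, its eigenspace being a highest weight line. Let $\Pi$ be the corresponding spectral projection. Then $e^{-t|\omega|^2}\pi(\exp tV(x))\to\Pi$ as $t\to+\infty$, and \eqref{eq:scale} gives
$$F(x)=\trace(A\pi(x)\Pi),\qquad\ip{V(x)}YF(x)=\trace(A\pi(x)\Pi\pi(Y))$$
for $Y\in\fg$. If $Y$ centralises $V_s$ then $\Pi\pi(Y)=\ip{V_s}Y\Pi$, so $\ip{V_n}Y=0$. The centraliser of $V_s$ contains $V_n$ and the form is non-degenerate on it. Hence $V_n=0$.

(iii) The group $L_x$ is connected. If $\fl_x$ is its Lie algebra, then the tangent space of $\Orb$ at $V(x)$ is $\fl_x^\perp$. For $Y\in\fl_x$ and $X\in\fg$, equation \eqref{eq:MC} gives
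$$\ip{Y(V)}X=\ip{X(V)}Y-\ip V{[X,Y]}=0\quad\text{at }x.$$
So $\fl_x$ annihilates $V$ at $x$, for every $x$. Fix $x$ and $Y\in\fl_x$, and put $v(t)=V(x\exp tY)$. The centraliser depends smoothly on the point of $\Orb$, so $|v'(t)|\le C|v(t)-v(0)|$ for small $t$. Thus $v$ is constant. By analytic continuation $DF=V(x)F$ on $xL_x$, which gives $F(xl)=\chi_x(l)F(x)$ and $V(xl)=V(x)$.

Finally, for $y\in xL_x$ the curve $\epsilon\mapsto V_{F+\epsilon F'}(y)$ lies in $\Orb$. Its derivative $D(F'/F)(y)$ at $\epsilon=0$ is therefore orthogonal to $\fl_y=\fl_x$. Hence $F'/F$ is constant on $xL_x$.
\end{proof}

\section{The simple Lie groups}

In this section we show that two independent members of an eigenfamily on a simple group of rank at least two always have a common zero.

\begin{lemma}\label{lemm:zeros}
If an eigenfamily $\{P,Q\}$ has no common zero in $K$, then it has none in $G$.
\end{lemma}

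\begin{proof}
Put $S=|P|^2+|Q|^2$, so that $\sum_aZ_a(S)^2=\mu S^2$. Suppose that $S$ has zeros and let $d>0$ be the least value of $\rho$ at a zero. For a positive integer $j$ let $z_j$ minimise the proper function $\rho^2+jS$. Then $Z_a(\rho^2)=-jZ_a(S)$ at $z_j$, so by \eqref{eq:rho}
$$\rho(z_j)^2=-\mu\,(jS(z_j))^2.$$
On the other hand $\rho(z_j)^2+jS(z_j)\le d^2$. A subsequence of $(z_j)$ thus converges to a zero of $S$, and along it $\rho(z_j)\to d$ and $jS(z_j)\to0$. This gives $d=0$, a contradiction.
\end{proof}

\begin{theorem}\label{theo:simple}
Let $K$ be simple, and let $\{P,Q\}$ be a linearly independent eigenfamily without common zeros in $K$. Then $K=\SU2$.
\end{theorem}

\begin{proof}
We apply Proposition \ref{prop:structure} to the span $\mathcal E$ of $P$ and $Q$. Here $\omega\ne0$. By Lemma \ref{lemm:zeros}, the manifold
$$E=\{(x,[F])\in G\times\mathbb P(\mathcal E)\,|\ F(x)\ne0\}$$
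is a bundle over $G$ with fibre $\cn$. It is therefore homotopy equivalent to $K$. With real coefficients,
$$H^1(E)=H^2(E)=0\ \ \text{and}\ \ \dim H^3(E)=1.$$
Define $V,V':E\to\Orb$ and $\psi:E\to S^3\subset\cn^2$ by
$$V=V_F(x),\qquad V'=\Ad(x)V_F(x),\qquad\psi=\frac{(P,Q)}{\sqrt{|P|^2+|Q|^2}}(x).$$
Let $L\subset G$ be the centraliser of $\omega$ and $\chi$ its character with differential $\ip\omega\cdot$. Let $T_0\subset T$ be the identity component of the centre of $L\cap K$. For $t\in T_0$ put
$$(x,[F])\cdot t=(xata^{-1},[F]),\quad\text{where }V_F(x)=\Ad(a)\omega.$$
This does not depend on the choice of $a\in G$. By Proposition \ref{prop:structure}(iii) it is a smooth free action which preserves $V$ and $V'$ and multiplies $\psi$ by $\chi(t)$. Let $\sigma\in H^3(E)$ be the pull-back by $\psi$ of a generator of $H^3(S^3)$.

\emph{Step 1: $\sigma$ spans $H^3(E)$.} As $i\omega\in\Lie(T_0)$, there is a circle in $T_0$ on which $\chi$ has degree $k\ne0$. If $\alpha$ is the standard connection form of the Hopf fibration, then $\theta=\psi^*\alpha/k$ is a connection form for the action of this circle on $E$. A non-zero multiple of $\sigma$ is represented by $\theta\wedge d\theta$. Its integral over the fibres is a non-zero multiple of the Euler class. That class does not vanish, by the Gysin sequence and $H^1(E)=0$. So $\sigma\ne0$.

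\emph{Step 2: $L=T^\cn$.} Otherwise $L$ contains a root subgroup $\SU2\subset K$. Fix $(x,[F])$ and $a$ as above and consider
$$\SU2\to E,\qquad l\mapsto(xala^{-1},[F]).$$
Its projection to $G$ is homotopic to the inclusion. The closed form $g([X,Y],Z)$ on $K$ restricts to a volume form on $\SU2$, so our map is non-zero on $H^3$. But $\chi$ is trivial on $\SU2$, so $\psi$ is constant on the image. This contradicts Step 1.

\emph{Step 3: $K$ has rank one.} By Step 2, $T_0=T$ and $\Orb=G/T^\cn$, which is homotopy equivalent to $K/T$. If $\dim T\ge2$, choose a circle $S^1\subset T\cap\ker\chi$. Let $B=E/S^1$ and let $\epsilon\in H^2(B)$ be the Euler class. By the Gysin sequence, $\epsilon$ is a basis of $H^2(B)$. The map $\psi$ descends to $B$, so the first arrow in the exact sequence
$$H^3(B)\longrightarrow H^3(E)\longrightarrow H^2(B)\xrightarrow{\ \cup\,\epsilon\ }H^4(B)$$
is onto. Hence $\epsilon^2\ne0$.

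In Borel's description of $H^*(K/T)$, the Weyl invariant quadratic form gives a relation $\sum y_i^2=0$, where $(y_i)$ is a basis of $H^2(\Orb)$. For any map $f:B\to\Orb$ we have $f^*y_i=c_i\epsilon$ with $c_i\in\rn$, so $\sum c_i^2=0$. Thus $f^*$ vanishes on $H^2(\Orb)$. This applies to $V$ and $V'$, which descend to $B$.

Now take a character $\eta$ of $T^\cn$ which is non-trivial on $S^1$, and let $\mathcal L$ be the associated homogeneous line bundle on $\Orb$. At a point $(x,[F])\in E$, the action of $x$ is an isomorphism $\mathcal L_V\to\mathcal L_{V'}$. Moving the point by $t\in S^1$ multiplies this isomorphism by $\eta(t)$. So the line bundle $\operatorname{Hom}(V^*\mathcal L,V'^*\mathcal L)$ on $B$ is associated to $E\to B$ by a non-trivial character of $S^1$. Its real Chern class is then a non-zero multiple of $\epsilon$, whereas by the preceding paragraph it is zero. This contradiction shows that $\dim T=1$.
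\end{proof}

\section{The semisimple Lie groups}

We now prove Theorem \ref{theo:global}. Baird and Wood \cite{Bai-Woo} showed that, up to an isometry of $S^3$, every non-constant harmonic morphism from $S^3$ to a surface is the Hopf map followed by a weakly conformal map. The antipodal map of $\cn P^1$ commutes with $\SU2$, so the non-constant harmonic morphisms $\SU2\to\cn P^1$ are the maps
\begin{equation}\label{eq:hopf}
x\mapsto R(x^{\pm1}(p)),\qquad p\in\cn P^1,\ R\text{ rational and non-constant}.
\end{equation}

Let $\fb_p\subset\mathfrak{sl}_2(\cn)$ be the stabiliser of $p$. We say that a complex tangent vector \emph{annihilates} a map to $\cn P^1$ if it does so in holomorphic charts. A smooth map $\SU2\to\cn P^1$ is a rational function of $x(p)$ if and only if it is annihilated by the left-invariant fields from $\fb_p$. The same holds for $x^{-1}(p)$ and right-invariant fields. Any two different such spaces of fields span the complexified tangent space at a generic point. So the sign and the point $p$ in \eqref{eq:hopf} are determined by the map.

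\begin{proof}[Proof of Theorem \ref{theo:global}]
An \emph{$i$-slice} of $K$ is obtained by fixing all variables except $x_i$. The factors are orthogonal, so $\tau=\sum\tau_i$ and $\kappa=\sum\kappa_i$. A map which is a harmonic morphism on every slice is therefore one on $K$. This applies to the maps \eqref{eq:tower}.

For the converse we use induction on $m$. Let $\phi:K\to\cn P^1$ be a non-constant harmonic morphism. Near each point $\phi$ or $1/\phi$ is a harmonic function, hence real analytic. So $\phi=P/Q$ as in Proposition \ref{prop:converse}. Since the germs of $P$ and $Q$ are coprime, they have no common zero in $K$.

Let $\omega=\sum\omega_i$ be the weight of their span $\mathcal E$. By Proposition \ref{prop:structure}(i) and (ii), each $F\in\mathcal E$ satisfies
$$\tau_i(F)=-\ip{\omega_i}{\omega_i+2\delta}F,\qquad\kappa_i(F,F)=-|\omega_i|^2F^2.$$
So $\{P,Q\}$ restricts to an eigenfamily on every slice. Suppose that $\phi$ is constant on some $i$-slice. Then some $F\in\{P,Q\}$ has no zero there, and integrating $\tau_i(\log F)=-2\ip{\omega_i}\delta$ over the slice gives $\omega_i=0$. In that case $\phi$ is independent of $x_i$ and the induction hypothesis applies.

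By Theorem \ref{theo:simple} we may thus assume that all $K_i=\SU2$ and that $\phi$ has the form \eqref{eq:hopf} on every slice. For fixed $i$, the two signs divide the connected space of $i$-slices into two disjoint sets. Both are closed, by the criterion above and the compactness of $\cn P^1$. So the sign depends only on $i$. Inverting some of the variables, which is an isometry, we make all signs positive. We obtain maps $p_i:K\to\cn P^1$, with $p_i$ independent of $x_i$, such that
$$\fb(x)=\fb_{p_1(x)}\oplus\dots\oplus\fb_{p_m(x)}\subset\fg$$
annihilates $\phi$ at $x$.

We claim that $\fb(x)$ also annihilates each $p_i$. By Lemma \ref{lemm:zeros}, $P$ and $Q$ remain coprime on the complexification of an $i$-slice. There they are therefore homogeneous polynomials, of the same positive degree, in $x_iv$, where $v\in\cn^2$ spans $p_i$. Differentiating along $\fb_{p_i}$, we see that for $F\in\mathcal E$ with $F(x)\ne0$ the $i$-th component $V_{F,i}(x)$ of $V_F(x)$ lies in $\fb_{p_i(x)}$, and that $p_i(x)$ is its eigenline for the positive eigenvalue. So $p_i$ is a holomorphic function of $V_F$. It is thus real analytic and, by Proposition \ref{prop:structure}(iii), annihilated at $x$ by each $V_{F,j}(x)$. Wherever the $j$-th component of $D\phi$ is defined and non-zero, $V_{F,j}(x)$ runs through an affine line in $\fb_{p_j(x)}$ as $F$ varies. This line misses $0$, so it spans $\fb_{p_j(x)}$. Such points are dense, and the claim follows by continuity.

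It follows that $p_i$ is a harmonic morphism on every slice, hence on $K$. By induction it is constant or of the form \eqref{eq:tower}. In the latter case write $p_i=R_i(x_j^{\pm1}(q))$, where $x_j$ is the outermost variable. By the claim and the uniqueness in \eqref{eq:hopf}, the sign is positive and $q=p_j$. In particular $p_j$ depends on fewer variables than $p_i$. Put $z_i=x_i(p_i)$. After renumbering the factors, each $p_i$ is constant or a rational function of some $z_j$ with $j<i$.

Consequently $z=(z_1,\dots,z_m):K\to(\cn P^1)^m$ is a surjective submersion whose fibres are products of circles. The $2m$-dimensional space $\fb(x)$ contains the tangent space of the fibre and annihilates each $z_i$, so $dz$ maps it onto the $(0,1)$-vectors. As it annihilates $\phi$, we have $\phi=R\circ z$ with $R:(\cn P^1)^m\to\cn P^1$ holomorphic. The pull-back by $R$ of a generator of $H^2(\cn P^1)$ has square zero, so $R$ has non-zero degree in at most one variable. Hence $\phi$ is a rational function of a single $z_i$, and so is of the form \eqref{eq:tower}.
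\end{proof}

\appendix
\section{}\label{app}

Here we prove Theorem \ref{theo:regular}. A real analytic solution $F\not\equiv0$ of \eqref{eq:log} extends holomorphically to some tube $\Omega_r$, $0<r\le\infty$. We shall continue it to all of $G$ and bound its growth. Put
$$u=\log|F|^2\ \ \text{and}\ \ \square=\sum_aZ_a^2.$$
The function $u$ is plurisubharmonic, and $\square$ commutes with left and right translations.

\begin{lemma}
On $\Omega_r$ we have $\square u=c$ in the sense of distributions.
\end{lemma}

\begin{proof}
This is clear where $F\ne0$. Near a smooth point of the zero set write $F=w^kf$, where $w$ is a coordinate and $f$ has no zeros. By \eqref{eq:log}, $\tau(w)/w-\kappa(w,w)/w^2$ extends to the holomorphic function $b=(c-\tau(\log f))/k$. So $\kappa(w,w)=w(\tau(w)-bw)$. As distributions, $\partial_w\log|w|^2=1/w$ and $w\,\partial_w(1/w)=-1/w$. Hence
$$\square\log|w|^2=\kappa(w,w)\,\partial_w(1/w)+\tau(w)/w=b,$$
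and $\square u=c$ near such a point.

Thus $\square u-c$ is supported in an analytic set of real codimension at least four. Near a smooth point of this set take standard cut-off functions $\chi_\epsilon$, equal to $1$ near the set and supported within distance $\epsilon$ of it. For a test function $\psi$, the $W^{2,3/2}$-norm of $\chi_\epsilon\psi$ is $O(\epsilon^{2/3})$. Since $u\in L^3_{\mathrm{loc}}$,
$$(\square u-c)(\psi)=(\square u-c)(\chi_\epsilon\psi)\to0.$$
The support therefore lies in an analytic set of smaller dimension, and we conclude by induction.
\end{proof}

Let $e$ be the identity of $K$ and $B_s\subset K$ the closed ball of radius $s$ about $e$. With normalised Haar measure put
$$N(z)=\int_Ku(zk)\,dk.$$
The proof of (ii) below adapts the stress-energy and monotonicity arguments for harmonic maps, see \cite{Bai-Eel,Pri}.

\begin{lemma}\label{lemm:estimates}
The function $N$ is finite and convex on the ball $\Omega_r/K$ in $G/K$. There is a constant $C$, depending only on $(K,g)$ and $c$, such that for $z\in\Omega_r$ and $0<s\le1/2$
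\begin{enumerate}
\item[i.] $u(z)\le N(z)+C$,
\item[ii.] $\max_{k\in B_s}u(zk)\ge N(z)-C\log(1/s)$,
\item[iii.] $u(z)\le N(e)+C(1+\rho(z))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi\ge0$ be a test function on $\fg$ of integral one, depending only on a Hermitian norm. On any smaller tube the functions
$$u_\eta(z)=\int_\fg u(\exp(\eta Y)z)\chi(Y)\,dY$$
are, for small $\eta$, smooth plurisubharmonic solutions of $\square u_\eta=c$. They decrease to $u$ as $\eta\downarrow0$. Convexity and the three inequalities pass to decreasing limits. Finiteness follows from (i), since $F$ cannot vanish identically on $zK$. So it suffices to treat an arbitrary smooth plurisubharmonic solution $u$ on a tube.

For $H\in i\fk$ the function $\zeta\mapsto N(z\exp\zeta H)$ is subharmonic and depends only on $\re\zeta$. This proves convexity. Put
$$h=\sum_aZ_a\bar Z_au,\qquad\Theta_{ab}=(Z_a\bar Z_b+Z_b\bar Z_a)u.$$
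The real symmetric matrix $\Theta$ is positive semi-definite with trace $2h$. From $\square u=c$ and its conjugate we get
\begin{equation}\label{eq:real}
\sum_aX_a^2u=2h+2\re c,\qquad\sum_aY_a^2u=2h-2\re c.
\end{equation}
Since $X_a=Z_a+\bar Z_a$, and $\sum_aZ_a\bar Z_a$ commutes with right translations by $K$, we also get
\begin{equation}\label{eq:div}
\sum_aX_a\Theta_{ab}=\bar Z_b\square u+Z_b\overline\square u+\sum_aZ_a\bar Z_aX_bu=X_bh.
\end{equation}

(i) Identify $zK$ with $K$. By \eqref{eq:real}, $\int_Kh=-\re c$ and
\begin{equation}\label{eq:green}
u(zk)=N(z)-2\int_K\Gamma(k,l)h(zl)\,dl,
\end{equation}
where $\Gamma$ is the Green kernel of $-\tau$ with mean zero. It satisfies $-C\le\Gamma(k,l)\le C\operatorname{dist}(k,l)^{2-n}$. As $h\ge0$, (i) follows.

(ii) Regard $\Theta$ as a tensor on $zK$. We have $\nabla_{X_a}X_b=\frac12[X_a,X_b]$, and $\sum_a\Theta(X_a,[X_a,X_b])=0$ because $\operatorname{ad}X_b$ is skew. So \eqref{eq:div} says that $\Sigma=hg-\Theta$ is divergence free. Moreover $\Sigma\le hg$, $|\Sigma|\le Ch$ and $\trace\Sigma=(n-2)h$.

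Let $\xi$ be the gradient of $\frac12\operatorname{dist}(e,\cdot)^2$, so that $\nabla\xi=g+O(s^2)$ on a small ball $B_s$. Put $I(s)=\int_{B_s}h$. The divergence theorem for $\Sigma(\xi,\cdot)$ gives
$$sI'(s)\ge(n-2-Cs^2)I(s)$$
for $s$ below a fixed radius. Since $I\le-\re c$, it follows that $I(s)\le Cs^{n-2}$ for all $s$. The mean of $\Gamma(k,l)$ over $k\in B_s$ is at most $C\max(s,\operatorname{dist}(e,l))^{2-n}$. Now average \eqref{eq:green} over $B_s$ and split the integral into $B_s$ and $O(\log(1/s))$ dyadic shells. The contribution of each piece is bounded above by a constant, which proves (ii).

(iii) Let $N_0(z)=\int_KN(lz)\,dl$. Applying (i) to $u$, and then at $y=e$ to the solutions $y\mapsto u(yzk)$, gives $u\le N_0+2C$. The function $N_0$ is itself a smooth plurisubharmonic solution, invariant under $K\times K$. As a function on $\Omega_r/K$ it is convex, and by \eqref{eq:real} its Laplacian $\sum_aY_a^2N_0$ equals $-4\re c$. The eigenvalues of its Hessian therefore lie in $[0,-4\re c]$.

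At a point $\exp(H)K$ with $H\in\fa$ regular, the gradient of a $K$-invariant function corresponds to an element $W\in\fa$. By the standard formula for the principal curvatures of the $K$-orbits, the Hessian has the eigenvalues $\alpha(W)\coth\alpha(H)$ in the root directions. Hence $|\alpha(W)|\le4|c|$ for every root $\alpha$. Since $K$ is semisimple, the roots span $\fa$. So the gradient of $N_0$ is bounded by a constant, on the regular set and hence everywhere. As $N_0(e)=N(e)$, (iii) follows.
\end{proof}

The next proof combines Zerner's method of continuation across non-characteristic boundaries \cite{Zer} with Hartogs series. The preceding estimates allow us to deal with the zeros of $F$, where $\log F$ is singular.

\begin{lemma}\label{lemm:extension}
If $r<\infty$, then $F$ extends holomorphically to a larger tube.
\end{lemma}

\begin{proof}
Constants may now depend on $F$ and $r$. By Lemma \ref{lemm:estimates}(iii) we may assume that $|F|\le1$ on $\Omega_r$. Then $N\le0$, and by convexity $N(\exp H)\ge2N(e)-N(\exp(-H))\ge2N(e)$. So by Lemma \ref{lemm:estimates}(ii),
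\begin{equation}\label{eq:lower}
\max_{k\in B_s}|F(zk)|\ge s^C\qquad(z\in\Omega_r,\ 0<s\le1/2).
\end{equation}

Fix $p\in\partial\Omega_r$ and choose holomorphic coordinates $(w,t)\in\cn^{n-1}\times\cn$ centred at $p$ with
$$\rho-r=\re t+O(|w|^2+|t|^2).$$
By \eqref{eq:rho}, $\kappa(t,t)=-1$ at $p$. So the hypersurfaces $t=\mathrm{const}$ are non-characteristic for $\tau$ near $p$.

Let $\epsilon>0$ be small and $\ell=\log(1/\epsilon)$. No constant below depends on $\epsilon$. By \eqref{eq:lower} with $z=(0,-\epsilon)$ and $s=\epsilon^2$, there is a point
$$(w_0,t_0)=(0,-\epsilon)+O(\epsilon^2)\quad\text{with}\quad\log|F(w_0,t_0)|\ge-C\ell.$$
Write $U_s=\{|w-w_0|<s\}$. For $R=a\sqrt\epsilon$, with a small constant $a>0$, the set $U_{8R}\times\{|t-t_0|<\epsilon/2\}$ lies in $\Omega_r$. On it we expand
\begin{equation}\label{eq:series}
F(w,t)=\sum_{j\ge0}f_j(w)(t-t_0)^j,\qquad|f_j|\le(2/\epsilon)^j.
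\end{equation}
For $w\in U_{2R}$ let $d(w)$ be the smaller of $R$ and the distance from $w$ to $\{f_0=0\}$.

If $d(w)>0$, then $\log f_0$ and $f_1/f_0$ are holomorphic on the ball of radius $d(w)$ about $w$. Take them as Cauchy data on $t=t_0$ for the linear equation $\tau(v)=c$. After rescaling by $d(w)$, the coefficients of this equation are uniformly bounded, and that of $\partial_t^2$ is bounded away from zero. In the linear Cauchy--Kovalevskaya theorem the domain of existence depends only on such bounds, and not on the size of the data, see \cite[Section 9.4]{Hor}. So $v$ is holomorphic on the polydisc of radius $b\,d(w)$ about $(w,t_0)$, where $b>0$ is a constant. By uniqueness $e^v=F$ near $(w,t_0)$. Hence
\begin{equation}\label{eq:radius}
\limsup_{j\to\infty}\tfrac1j\log|f_j(w)|\le-\log(b\,d(w)).
\end{equation}

We next show that $d$ is rarely much smaller than $R$. We have $|f_0|\le1$ on $U_{8R}$ and $\log|f_0(w_0)|\ge-C\ell$. By Jensen's formula, $\{f_0=0\}\cap U_{4R}$ has $(2n-4)$-dimensional volume at most $C\ell R^{2n-4}$. By Lelong's inequality, its part in a ball of radius $s$, centred on it and contained in $U_{4R}$, has volume at least $s^{2n-4}/C$. For $s\le R$ the set $\{f_0=0\}\cap U_{3R}$ is therefore covered by $C\ell(R/s)^{2n-4}$ balls of radius $2s$. So $\{d<s\}$ fills a proportion at most $C\ell(s/R)^2$ of $U_{2R}$. The mean of $R/d$ over $U_{2R}$ is thus at most $C\ell$, and by concavity the mean of $\log(R/d)$ is at most $\log(C\ell)$.

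The functions
$$v_j=\max\big(0,\tfrac1j\log|f_j|+\log(bR)\big)$$
are plurisubharmonic and bounded uniformly in $j$. By \eqref{eq:radius}, $\limsup v_j\le\log(R/d)$. On $U_R$, the sub-mean value inequality bounds $v_j$ by $4^{n-1}$ times its mean over $U_{2R}$. Fatou's lemma now gives
$$\limsup_{j\to\infty}\ \sup_{U_R}v_j\le4^{n-1}\log(C\ell).$$
Hence the series \eqref{eq:series} converges locally uniformly on
$$U_R\times\{|t-t_0|<bR\,(C\ell)^{-4^{n-1}}\}.$$
Since $R=a\sqrt\epsilon$, for small $\epsilon$ this set contains the ball of radius $2\epsilon$ about $p$. The intersection of that ball with $\Omega_r$ is connected and contains $(w_0,t_0)$. So $F$ extends across $p$. As $\partial\Omega_r$ is a smooth compact hypersurface, these local extensions agree on a collar, by the identity theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:regular}]
By Lemma \ref{lemm:extension}, the largest tube to which $F$ extends is $G$. By Lemma \ref{lemm:estimates}(iii), $|F|\le Ce^{C\rho}$ there. Lemma \ref{lemm:growth} with $H=\nu$ shows that every constituent $\nu$ of $F$ satisfies $|\nu|\le C$. There are only finitely many such weights, so $F\in\cn[G]$.
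\end{proof}

\end{document}
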